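\documentclass[10pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\title{Steady Euler flows on the three-sphere have unknotted closed orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\inn}{{\rm int\,}}
\newcommand{\supp}{{\rm supp\,}}

\begin{document}

\maketitle

\section{Introduction}\label{sec:intro}

A closed orbit of a flow on the three-sphere is a knot, and one may ask
which knots are unavoidable. For arbitrary smooth flows without zeroes
none is~\cite{Ku}. For flows of symplectic or hydrodynamical origin the
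following is known.

(1) The Reeb vector field of a contact form on $S^3$ has an unknotted
closed orbit (Hofer--Wysocki--Zehnder~\cite{HWZ}; see also
Cioba--Wendl~\cite{CW}).

(2) A real analytic steady Euler flow without zeroes on $S^3$ has an
unknotted closed orbit (Etnyre--Ghrist~\cite{EG}).

(3) The Reeb vector field of a stable Hamiltonian structure on $S^3$ has
a closed orbit (Hutchings--Taubes~\cite{HT}, Rechtman~\cite{Re}). So does
a steady Euler flow without zeroes whose Bernoulli function is real
analytic (Cieliebak--Volkov~\cite{CV3}).

The results in (3) say nothing about knot types. The proof of (2) rests
on a dichotomy: an analytic Euler flow is either a Reeb flow, so that (1)
applies, or it has a first integral with stratified singular levels. The
dichotomy fails for smooth flows, and the smooth version of (2) has
remained open, even for constant Bernoulli function. We prove it here.

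\begin{theorem}\label{thm:main}
Every smooth steady Euler flow without zeroes on $S^3$ has an unknotted
closed orbit.
\end{theorem}

The same argument adds the knot type to the first statement in (3).

\begin{theorem}\label{thm:SHS}
The Reeb vector field of every stable Hamiltonian structure on $S^3$ has
an unknotted closed orbit.
\end{theorem}

{\bf Definitions. }
Throughout, $X$ is a smooth vector field without zeroes on $S^3$ which
preserves a volume form $\mu$. We write $\varphi_t$ for its flow and
$\om:=i_X\mu$ for the associated closed $2$-form. The {\em flux} of a
piecewise smooth singular $2$-chain $D$ is $\int_D|\om|$. An {\em unknot}
is a closed curve which bounds an embedded disc.

The field $X$ is a {\em steady Euler flow} if $\nabla_XX=-\nabla p$ for
some Riemannian metric and some function $p$. The form $\mu$ need not be
the Riemannian volume. In terms of the $1$-form $\lambda$ dual to $X$ and
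the {\em Bernoulli function} $h=p+|X|^2/2$ we then have
\begin{equation}\label{eq:Euler}
   i_Xd\lambda=-dh,\qquad \lambda(X)>0.
\end{equation}
A {\em stable Hamiltonian structure} is a pair $(\om,\lambda)$ with
$d\om=0$, $\lambda\wedge\om>0$ and $d\lambda=f\om$ for a smooth function
$f$. Its {\em Reeb vector field} is the field $X$ with
$i_X(\lambda\wedge\om)=\om$.

We call $X$ {\em weakly stable} if there are a continuous $1$-form $\nu$
and a bounded measurable function $\sigma$ such that
\begin{equation}\label{eq:weak}
   \nu(X)>0\qquad\text{and}\qquad d\nu=\sigma\om
\end{equation}
in the sense of distributions. The Reeb vector field of a stable
Hamiltonian structure is weakly stable with $\nu=\lambda$. We will show
that steady Euler flows on $S^3$ are weakly stable as well. Both theorems
are therefore special cases of the following one.

\begin{theorem}\label{thm:weak}
Every weakly stable vector field on $S^3$ has an unknotted closed orbit.
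\end{theorem}

\begin{example}
The Reeb flow on an irrational ellipsoid is a steady Euler flow for a
suitable metric. It has exactly two closed orbits, and both are
unknotted. So the unknot is the only knot type which occurs in all the
flows of Theorem~\ref{thm:main}.
\end{example}

{\bf Sketch of proof. }
We start from the strategy by which Cieliebak and Volkov~\cite{CV2} put
stable Hamiltonian structures on open books. One changes the $1$-form so
that the manifold splits into integrable regions and regions where
$d\lambda$ is a controlled multiple of $\om$, and then joins the latter
across the former by $T^2$-invariant forms. A smooth Euler flow need not
have a smooth stabilizing form~\cite{CV3}. But if one accepts a
measurable proportionality factor, the strategy goes through on $S^3$ and
gives weak stability (Section~\ref{sec:structure}).

The factor $\sigma$ may take both signs, so we cannot pass to a contact
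manifold. In place of an open book we use a flow-spine~\cite{Is,BP} built
from transverse discs of a small radius $\delta$. Its dual triangulation
has edges which are oriented by the flow and weighted by flux. We sweep
out $S^3$ by spheres whose weight is bounded independently of $\delta$. A
min-max argument produces a sphere of bounded weight which contains a
simple closed curve following the flow (Section~\ref{sec:comb}). This
curve is an unknot, it is an almost closed orbit, and it bounds a disc of
bounded flux (Section~\ref{sec:almost}). By~\eqref{eq:weak} the flux
bounds its period, and we can let $\delta$ tend to zero
(Section~\ref{sec:proof}).

The min-max argument is modelled on thin position and on the recognition
of $S^3$, as developed by Gabai~\cite{Ga}, Rubinstein~\cite{Ru} and
Thompson~\cite{Th}. Triangulations with oriented edges of the kind we
need were used by Calegari~\cite{Ca} for a combinatorial proof of
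Novikov's theorem. The arguments for commutation and termination of the
slides below are those of chip-firing~\cite{BLS}. We use no holomorphic
curves and none of the results (1--3). On the other hand, we do not
recover the statement on self-linking numbers in~\cite{HWZ}.

\section{Cycles on spheres in a directed triangulation}\label{sec:comb}

This section is purely combinatorial. All objects are piecewise smooth.
The simplices of a triangulation are required to be embedded, but two of
them may have several faces in common.

{\bf Directed triangulations. }
A triangulation of $S^3$ is {\em directed} if its edges $e$ are oriented
and carry weights $w_e>0$ with the following properties.
\begin{description}
\item[(T1)] The orientations order the vertices of each tetrahedron
  linearly.
\item[(T2)] For each vertex $v$, the subcomplexes $O_v$ and $I_v$ of the
  link of $v$ spanned by the outgoing and by the incoming edges are
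  nonempty and connected.
\item[(T3)] At each vertex, the outgoing and the incoming edges have the
  same total weight.
\end{description}
Conditions (T1) and (T2) are taken from~\cite{Ca}. We fix a directed
triangulation for the rest of the section.

{\bf Patterns. }
A {\em pattern} $P$ consists of the following data, up to isotopy:
finitely many {\em points} in the interiors of the edges; in each
triangle, disjoint {\em arcs} which join the points on its boundary in
pairs; and a black and white colouring of the vertices such that an edge
carries an odd number of points iff its ends have different colours. We
number the points on an edge along its orientation. The {\em weight}
$w(P)$ is the sum, over all points, of the weight of the edge containing
the point. There are two patterns without points, the white one and the
black one.

In the boundary of a tetrahedron the arcs form closed curves. Spanning
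these by disjoint discs we get a closed surface $S(P)$. We call $P$ {\em
spherical} if all components of $S(P)$ are spheres. Conversely, a closed
surface in general position whose complementary regions are coloured
alternately has a pattern $P$; closed curves inside triangles are
ignored. The surface $S(P)$ arises from the given one by compressing and
by discarding components. So the pattern of a union of disjoint spheres
is spherical.

In a triangle with vertices $u<v<x$ there are three kinds of arcs.
\begin{itemize}
\item A {\em level arc} joins the sides $uv$ and $ux$.
\item A {\em rising arc} joins $uv$ or $ux$ to $vx$. We orient it towards
  $vx$.
\item A {\em returning arc} has both ends on one side. It is {\em low} if
  this side is $uv$ or $ux$.
\end{itemize}
The {\em base} of a point is the initial vertex of its edge. A level arc
preserves the base, and a rising arc moves it forward along an edge. A
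{\em walk} is a sequence of points in which each is joined to the next by
a level arc, or by a rising arc traversed in its direction. A {\em cycle}
is a simple closed curve on $S(P)$ which contains a rising arc and is of
one of two types. Either it is a closed walk, or it consists of a walk
between two points on the same edge and a chord joining these points in
one of the discs of $S(P)$.

{\bf Moves. }
We consider three moves on patterns.

{\em Saddle. }Two patterns with the same points and colours differ by a
saddle if their arcs differ in only one triangle, and there in exactly
two arcs.

{\em Cancellation. }Let $p,q$ be consecutive points on an edge. To get
$P_{pq}$ we delete them and, in each triangle containing the edge, join
the arcs which end at $p$ and $q$. If these are the same arc we delete it.

{\em Slide. }The {\em $k$-th level at a vertex $v$} consists of the $k$-th
points of its outgoing edges. It is {\em full} if each outgoing edge
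carries at least $k$ points and, in each triangle with lowest vertex $v$,
the two points of this level are joined by an arc. If the first level is
full, we can {\em slide at $v$}. This means that we delete the first
level, add a last point to each incoming edge, and change the colour of
$v$. In a triangle with lowest vertex $v$ we delete the arc between the
two deleted points. In a triangle with middle vertex $v$ we move the end
of an arc from the deleted point to the new one. In a triangle with
highest vertex $v$ we join the two new points.

A {\em path} is a finite sequence of {\em spherical} patterns in which
neighbours are related by one of these moves or its inverse. By general
position, an isotopy of a union of spheres which avoids the vertices
gives a path. Indeed, a tangency with an edge causes a cancellation or
its inverse, and a tangency with a triangle causes at most a saddle.

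We can now state the result of this section.

\begin{theorem}\label{thm:comb}
Suppose that the white pattern is joined to the black one by a path of
patterns of weight $\leq W$. Then some spherical pattern of weight
$\leq W$ has a cycle.
\end{theorem}

The proof needs four lemmas.

\begin{lemma}\label{lem:moves}
Let $P$ be spherical and let $p,q$ be consecutive points on an edge.

(a) $P_{pq}$ is spherical iff $p$ and $q$ lie on different components of
$S(P)$ or on a common closed curve in the boundary of some tetrahedron.
In particular, it is spherical if $p$ and $q$ are joined by an arc.

(b) A slide preserves the weight and changes $S(P)$ by an isotopy.

(c) If a slide is possible in $P$ and deletes neither $p$ nor $q$, then
it is possible in $P_{pq}$ and commutes with the cancellation. If slides
at two different vertices are possible in $P$, then they can be performed
in either order, with the same result.
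\end{lemma}

\begin{proof}
(a) Attach to $S(P)$ a thin tube around the segment $pq$. The result has
pattern $P_{pq}$. If $p,q$ lie on different components, it is a union of
spheres. If $p,q$ lie on the same disc in a tetrahedron, then the segment
$pq$ and an arc in this disc bound a bigon in the tetrahedron whose
interior misses $S(P)$. Pushing $S(P)$ across the bigon gives a union of
spheres with pattern $P_{pq}$. In the remaining case the tubed surface
has a torus component. In each tetrahedron around the edge the tube joins
two different discs by a band. So the tubed surface equals $S(P_{pq})$,
and $P_{pq}$ is not spherical.

(b) The weight is preserved by (T3). The first level at $v$, its level
arcs, and the triangular discs which they bound form a copy of $O_v$ in
$S(P)$. By (T2), $O_v$ and its complement in the link are connected, so
this copy has a disc neighbourhood in $S(P)$. Pushing this disc across
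$v$ realizes the slide. It removes a triangular disc from each
tetrahedron with lowest vertex $v$, and adds one to each tetrahedron with
highest vertex $v$. In the other tetrahedra at $v$ it pushes one disc
across $v$.

(c) The slide at $v$ needs only the first level at $v$ and the arcs
between its points. These are unaffected by the other move, and the
moves modify different ends of arcs.
\end{proof}

\begin{lemma}\label{lem:exchange}
Let $P$ be spherical and let $p,q$ and $p',q'$ be pairs of consecutive
points. Suppose that $P_{pq}$ is spherical and that $p',q'$ are joined by
an arc. Then $P_{pq}$ and $P_{p'q'}$ are joined by a path of patterns of
weight $<w(P)$.
\end{lemma}

\begin{proof}
If the pairs coincide there is nothing to prove. If they are disjoint,
then $p',q'$ are still joined by an arc in $P_{pq}$. So
$(P_{pq})_{p'q'}=(P_{p'q'})_{pq}$ is spherical, and it is a neighbour of
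both patterns.

Suppose finally that the pairs share one point, say $q=p'$. There is a
union of spheres $S$ with pattern $P$, together with a bigon $E$ between
the segment $pq$ and $S$, such that $E$ meets the $2$-skeleton only in
this segment. Indeed, if $p,q$ lie on a common disc we take $S=S(P)$.
Otherwise they lie on different components by Lemma~\ref{lem:moves}(a),
and we connect these by a tube inside a tetrahedron, parallel to $pq$.
The arc from $q$ to $q'$ cuts a bigon $E'$ off its triangle, and
$E\cap E'=\{q\}$.

A neighbourhood of $E\cup E'$ is thus a ball in which $S$ is the plane
$\{z=0\}$, the $1$-skeleton is the curve $(t,0,t^3-t)$, and $E,E'$ are
the two planar regions between the curve and the plane. Pushing $S$
across $E$ or across $E'$ gives two graphs over the plane, each of which
crosses the curve once transversely. They are isotopic, relative to the
boundary of the ball, through graphs with this property. This isotopy
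gives a path of constant weight from $P_{pq}$ to $P_{p'q'}$.
\end{proof}

\begin{lemma}\label{lem:walk}
Suppose that $P$ has no low returning arc and no cycle. Then from every
point there is a walk to a point in a full level. If the $k$-th level at
$v$ is full, then so are the earlier levels at $v$. In particular, a
slide is possible if $w(P)>0$.
\end{lemma}

\begin{proof}
Since there are no low returning arcs, the level arcs in a triangle are
nested around its lowest vertex, and they join $k$-th points to $k$-th
points for $k=1,2,\dots$ up to some number. This gives the second
assertion.

Take a point whose level, at the vertex $v$, is not full. Since $O_v$ is
connected, we can move along level arcs to a point whose arc in some
triangle with lowest vertex $v$ is not a level arc. This arc is then
rising, and we follow it. If repeating this never leads to a full level,
we obtain a closed walk containing a rising arc. This arc and a shortest
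walk from its end back to its beginning form a cycle.
\end{proof}

\begin{lemma}\label{lem:terminate}
A low returning arc survives all slides. Every infinite sequence of
slides which starts at a spherical pattern produces a low returning arc.
\end{lemma}

\begin{proof}
Consider a triangle $u<v<x$. A point on $uv$ or $ux$ can only be deleted
by a slide at $u$, and only if its arc in this triangle is a level arc.
This proves the first assertion.

Now consider an infinite sequence of slides. The number of points on an
edge goes down by one with each slide at its initial vertex, and up by
one with each slide at its final vertex. It stays bounded because the
weight is constant. As the $1$-skeleton is connected, there are
infinitely many slides at every vertex.

By (T3) the weighted edges form a real $1$-cycle, whose intersection
number with a component of $S(P)$ is zero. So this component contains
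points of both intersection signs, and hence an arc whose ends have
opposite signs. In its triangle $u<v<x$, such an arc either is returning
or joins $uv$ to $vx$. If it is not yet a low returning arc, finitely
many slides at $v$ move all its ends from $vx$ to $uv$. By the first
paragraph no end on $uv$ is deleted in the meantime. So it becomes a low
returning arc.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comb}]
Suppose that no spherical pattern of weight $\leq W$ has a cycle. The
weights of patterns form a discrete set. So there is a smallest number
$W_0\leq W$ such that the white and the black pattern are joined by a
path of patterns of weight $\leq W_0$. Only slides change colours, and no
slide is possible at weight zero, so $W_0>0$.

For spherical patterns of weight $<W_0$ we write $Q\sim Q'$ if they are
joined by a path of patterns of weight $<W_0$, and $[Q]$ for the
equivalence class. We will show that the white and the black pattern are
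equivalent, which contradicts the choice of $W_0$.

{\bf Step 1. }
We assign a class $\ell(P)$ to each spherical pattern $P$ of weight
$W_0$. By Lemmas~\ref{lem:walk} and~\ref{lem:terminate}, finitely many
slides lead from $P$ to a pattern $P^*$ with a low returning arc. Choose
an innermost one, so that its ends $p,q$ are consecutive, and set
$$
   \ell(P):=[P^*_{pq}].
$$
This does not depend on the choices. Indeed, by
Lemma~\ref{lem:moves}(c), any two sequences of slides from $P$ can be
continued to a common pattern. The two chosen arcs survive by
Lemma~\ref{lem:terminate}, and the classes obtained by cancelling their
ends do not change by Lemma~\ref{lem:moves}(b,c). In the common pattern
these classes agree by Lemma~\ref{lem:exchange}. It also follows that
$\ell$ is invariant under slides.

{\bf Step 2. }
{\em If $P$ is spherical of weight $W_0$ and $P_{pq}$ is spherical, then
$\ell(P)=[P_{pq}]$.}

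If $P$ has a low returning arc, this is Lemma~\ref{lem:exchange}.
Suppose it has none. We will find a pattern $P'$, obtained from $P$ by
one or two slides, and consecutive points $p',q'$ such that $P'_{p'q'}$
is spherical and equivalent to $P_{pq}$. This suffices: we have
$\ell(P')=\ell(P)$, and by Lemma~\ref{lem:terminate} finitely many
repetitions lead to a pattern with a low returning arc.

Let $p$ precede $q$, and let $v$ be their base. If some possible slide
does not delete $p$, we perform it and use Lemma~\ref{lem:moves}(c).
Otherwise, by Lemma~\ref{lem:walk}, the first level at $v$ is full and
contains $p$, and all full levels are at $v$. The point $q$ lies in the
second level.

We claim that the second level is full as well. If not, the first level
at $v$ is the only full one. By Lemma~\ref{lem:walk} there is a walk from
$q$ to this level, which we continue along level arcs to $p$. Take a
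shortest walk from $q$ to $p$. It contains a rising arc because level
arcs do not change the level. Moreover, it shows that $p$ and $q$ lie on
the same component of $S(P)$. By Lemma~\ref{lem:moves}(a) they then lie
on a common disc, and a chord in this disc closes the walk to a cycle.
This contradiction proves the claim.

So we can slide twice at $v$. Call the result $P'$. Let $Q$ be obtained
from $P$ by cancelling the first two points on every outgoing edge at
$v$. Equivalently, $Q$ is obtained from $P'$ by cancelling the last two
points on every incoming edge. Starting from $P_{pq}$, perform the
remaining cancellations one at a time along a spanning tree of $O_v$. At
each stage two parallel level arcs have been joined into one arc, which
connects the next pair of points. So all these patterns are spherical,
and $P_{pq}\sim Q$.

Next we find an incoming edge whose last two points $p',q'$ satisfy the
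criterion of Lemma~\ref{lem:moves}(a) in $P'$. If $p,q$ lie on different
components, then by Lemma~\ref{lem:moves}(b) any incoming edge will do.
Suppose that they lie on a common curve in the boundary of a tetrahedron
$T$. Then $v$ is not the lowest vertex of $T$, since otherwise the two
full levels would put $p$ and $q$ on two different triangular discs. So
$T$ contains an incoming edge at $v$. Both slides push this same curve
across $v$, so it passes through both new points $p',q'$ on that edge.

Thus $P'_{p'q'}$ is spherical. Cancelling along a spanning tree of $I_v$
gives $P'_{p'q'}\sim Q\sim P_{pq}$, as required.

{\bf Step 3. }
{\em If spherical patterns $P,P'$ of weight $W_0$ differ by a saddle,
then $\ell(P)=\ell(P')$.}

Without returning arcs, the arcs in a triangle are determined by the
numbers of points on its sides. So one of the patterns, say $P$, has a
returning arc. Let $p,q$ be the ends of an innermost one. Then $P_{pq}$
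is spherical. If this arc is one of the two changed by the saddle, then
$P'_{pq}=P_{pq}$. Otherwise it is also an arc of $P'$, so $P'_{pq}$ is
spherical, and it either equals $P_{pq}$ or differs from it by a saddle.
In both cases Step 2 gives $\ell(P)=[P_{pq}]=[P'_{pq}]=\ell(P')$.

{\bf Step 4. }
Take a path from the white to the black pattern with weights $\leq W_0$,
and in it a maximal run $P_1,\dots,P_k$ of patterns of weight $W_0$.
Neighbours in the run are related by saddles and slides, so
$\ell(P_1)=\ell(P_k)$ by Steps 1 and 3. The pattern $Q$ before the run
arises from $P_1$ by a cancellation, and the pattern $Q'$ after it arises
from $P_k$ by a cancellation. By Step 2,
$$
   [Q]=\ell(P_1)=\ell(P_k)=[Q'].
$$
So every such run can be bypassed, and the white and the black pattern
are equivalent. This is the desired contradiction.
\end{proof}

\section{Unknotted almost closed orbits}\label{sec:almost}

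In this section we apply Theorem~\ref{thm:comb} to a volume preserving
vector field $X$ without zeroes on $S^3$. No stability is assumed.

Choose $\tau>0$ such that no closed orbit has period $\leq 10\tau$. A
{\em flow box} is a set $\Delta\times[-3\tau,3\tau]\subset S^3$ with
coordinates $(x,y,t)$, where $\Delta\subset\R^2$ is a closed disc, in
which
$$
   X=\p_t,\qquad \om=dx\wedge dy.
$$
By compactness we find finitely many flow boxes, with central discs
$\Delta_k=\{t=0\}$ and smaller discs $\Delta_k'\subset\inn\Delta_k$, such
that every orbit segment of duration $\tau/2$ meets some $\Delta_k'$. As
usual, by subdividing the discs and moving the pieces along the flow we
can make the $\Delta_k$ pairwise disjoint. Choose $\tau_0\in(0,\tau/10)$
such that successive intersections of an orbit with $\bigcup\Delta_k$ are
at least $5\tau_0$ apart in time.

These data are fixed from now on. A {\em $\delta$-tube} is a subset
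$D\times[s,s+\tau]$ of one of the flow boxes, where $D$ is a round disc
of radius $\delta$.

\begin{proposition}\label{prop:almost}
There is a constant $C$ such that for all sufficiently small $\delta>0$
there exists a piecewise smooth loop $\gamma$ with the following
properties.
\begin{enumerate}
\item[(i)] $\gamma$ is a uniform limit of unknots.
\item[(ii)] $\gamma$ bounds a singular disc of flux at most $C$.
\item[(iii)] $\gamma$ is a concatenation of paths
  $\gamma_1,\dots,\gamma_n$ with $n\geq1$. Each $\gamma_k$ lies in a
  $\delta$-tube $D\times[s,s+\tau]$, starts at height $s$, ends at a
  height $\geq s+\tau_0$, and its projection to $D$ has length at most
  $C\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
We write $C$ for various constants which do not depend on $\delta$.

{\bf Step 1. }{\em Small discs.}
In each $\Delta_k$ consider the round discs of radius $\delta$ which are
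centred on a square lattice of mesh $6\delta/5$ and meet $\Delta_k'$.
Their interiors cover $\Delta_k'$. The parities of the lattice
coordinates divide them into four families of disjoint discs, which we
move forward by the flow for the times $0,\tau_0,2\tau_0,3\tau_0$. Doing
this for all $k$ we obtain disjoint transverse discs $D_1,\dots,D_N$ with
the following properties.
\begin{itemize}
\item Successive intersections of an orbit with $\bigcup D_i$ are at
  least $\tau_0$ apart, and every orbit segment of duration $\tau$ meets
  the interior of some $D_i$.
\item Each $D_i$ has flux $\pi\delta^2$, and $N\pi\delta^2\leq C$.
\end{itemize}
Let $V_i$ be the $\delta$-tube with bottom $D_i$. For small $\delta$, a
disc $D_j$ which meets $V_i$ is a graph, in the flow box of $V_i$, over a
region of the $(x,y)$-plane. We call this region its {\em shadow}. It has
area $\pi\delta^2$ and perimeter at most $C\delta$, and the height of the
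graph varies by at most $C\delta$. A point lies in at most
$\tau/\tau_0+2$ of these shadows, so comparing areas shows that at most
$C$ discs meet $V_i$.

After a small generic translation of the discs, the boundaries of the
shadows intersect transversely and without triple points. Since all
shadows have the same area, {\em no shadow contains another one}.

{\bf Step 2. }{\em The triangulation.}
Follow the orbit of each point of $D_i$ until it meets the next disc, and
let $B_i\subset V_i$ be the closure of the union of these segments. This
is the region over $D_i$ below a piecewise smooth positive function with
jumps, so it is a ball. The balls $B_i$ decompose $S^3$. The union
$\Sigma$ of their boundaries consists of the discs $D_i$ and their {\em
walls}, where the wall of $D_i$ is formed by the segments starting on
$\p D_i$. This is the flow-spine construction of~\cite{Is,BP}. The
polyhedron $\Sigma$ is simple, with the following strata.
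\begin{itemize}
\item A {\em face from $B_i$ to $B_j$} consists of a component $R$ of the
  set of points in $\inn D_j$ whose previous intersection lies in
  $\inn D_i$, together with the part of the wall of $D_j$ over
  $\overline R\cap\p D_j$.
\item Three balls meet along the upper rims of the walls, and along the
  orbit segments in which two walls meet. These curves form the {\em
  triple lines}.
\item Four balls $B_i,B_j,B_k,B_l$ meet at the points where an orbit
  arrives in $\inn D_l$ after passing successively through $\inn D_i$,
  $\p D_j$ and $\p D_k$.
\end{itemize}
All strata are cells. Indeed, $R$ is a component of the intersection of
the shadows of $D_i$ and $D_j$, minus the shadows of the discs lying
between them. If $R$ were not simply connected, it would surround one of
the latter, which would then be contained in the shadow of $D_j$. A
closed triple line without quadruple points would be the entire upper rim
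of the wall of one disc, lying inside a single other disc. Again one
shadow would contain another.

Hence this decomposition is dual to a triangulation of $S^3$
(see~\cite{BP,Ma}). It has a vertex $v_i$ for each ball, an edge for each
face, a triangle for each triple line, and a tetrahedron for each
quadruple point. We orient the edge $e$ dual to a face from $B_i$ to
$B_j$ from $v_i$ to $v_j$, and let $w_e>0$ be the flux of the face. The
walls contribute no flux.

At a quadruple point the four balls are distinct and ordered by time. So
the simplices are embedded and (T1) holds. The incoming faces of $B_i$
form the disc consisting of $D_i$ and its wall, and the outgoing faces
form the complementary disc in $\p B_i$. This gives (T2). Both discs have
flux $\pi\delta^2$, which gives (T3) and
\begin{equation}\label{eq:total}
   \sum_e w_e=N\pi\delta^2\leq C.
\end{equation}

We position the $1$-skeleton as follows. Let $v_i$ be the centre of
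$D_i$, moved forward by the time $\tau_0/3$. For a face from $B_i$ to
$B_j$ pick an orbit segment from a point $y\in\inn D_i$ to a point
$y'\in R$. The dual edge runs straight from $v_i$ to
$\varphi_{2\tau_0/3}(y)$, then along the orbit to $y'$, and then straight
to $v_j$. Here ``straight'' refers to the coordinates of the flow boxes.
In each $B_i$ these edges form a cone with vertex $v_i$, prolonged by
vertical segments. So they are the $1$-skeleton of a dual triangulation.
Each edge consists of three straight segments.

{\bf Step 3. }{\em A path of bounded weight.}
Choose, independently of $\delta$, a Morse function $F:S^3\to\R$ with two
critical points and with the following property. At each point of a flow
box and for each unit direction $\xi$, one of the derivatives
$\p_\xi F,\dots,\p_\xi^6F$ is nonzero. The pairs (point, direction) form
a compact $5$-dimensional family, so this holds for generic $F$ by jet
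transversality. By compactness and Rolle's theorem there is a number $K$
such that every straight segment in a flow box meets every level set of
$F$ in at most $K$ points. The same bound holds for all functions
sufficiently close to $F$, so we may assume that $F$ is in general
position with respect to the triangulation.

Colour the sublevel sets of $F$ black. The level spheres then lead from
the white to the black pattern through spherical patterns of weight at
most $3K\sum w_e$. This gives a path, except at the moments when a level
sphere crosses a vertex $v$.

Let $S_-$ and $S_+$ be level spheres just before and after such a moment.
We connect them as follows. Take a tiny round sphere $L$ around $v$ which
is disjoint from $S_-$. Create a small new sphere near $L$ inside a
tetrahedron. Let it grow into the boundary of a thin neighbourhood of a
disc in $L$ which is a regular neighbourhood of $O_v$. Now the first
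level at $v$ is full, and a slide turns the new sphere into $L$. Join $L$
to $S_-$ by a thin radial tube which misses the $1$-skeleton and is
attached away from the $2$-skeleton. This does not change the pattern.
The result is $S_-$ with a finger enclosing $v$, and widening the finger
isotopes it to $S_+$ without crossing $v$.

In this process each edge receives at most two extra points. So
by~\eqref{eq:total} the white and the black pattern are joined by a path
of weight at most $(3K+2)\sum w_e\leq C$.

{\bf Step 4. }{\em The loop.}
By Theorem~\ref{thm:comb} there is a spherical pattern $P$ with
$w(P)\leq C$ which has a cycle $c$. We isotope $S(P)$ into a thin
neighbourhood of $\Sigma$, as in the usual dual description of normal
surfaces~\cite{Ma}. It then consists of a parallel copy of the dual face
for each point of $P$, a strip along the dual triple line for each arc,
and a small disc near the dual quadruple point for each closed curve.

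Letting the neighbourhood shrink, we obtain a piecewise smooth map
$\Pi:S(P)\to\Sigma$ which is a uniform limit of embeddings. It maps each
copy of a face onto that face, collapses the strips to triple lines, and
collapses the small discs to points. Its flux is therefore $w(P)$.

The cycle $c$ passes through each copy of a face at most once. We let it
run along the boundary of this copy, and straight across the strips. Its
chord, if there is one, crosses a small disc. Thus $c$ is still a simple
closed curve on a sphere, and it bounds a disc in that sphere. So the
loop $\gamma:=\Pi(c)$ satisfies (i) and (ii).

To obtain (iii), cut $c$ at its rising arcs. On each of the resulting
pieces all points have the same base $v_i$. The image of the piece runs
along the boundaries of outgoing faces of $B_i$, so it lies in $V_i$.

Each of these faces is used at most twice. Indeed, along a sequence of
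level arcs the distance from $v_i$, counted in points, is constant unless
the pattern has a low returning arc, and the cycles constructed in
Lemma~\ref{lem:walk} and in Step 2 of the proof of
Theorem~\ref{thm:comb} lie in patterns without such arcs. We take $c$ to
be one of those cycles. Then a piece stays in one level, or in two if it
contains the chord. By Step 1, the projections to $D_i$ of the boundaries
of all outgoing faces have total length at most $C\delta$. So the same
kind of bound holds for the projection of the piece.

A piece with base $v_i$ ends on the triple line dual to a triangle
$v_i<v_j<v_k$, and the next piece has base $v_j$. The endpoint lies on
the wall of $D_j$. The orbit segment from the endpoint back to $D_j$ lies
in $V_i\cap V_j$, and it reaches $D_j$ at least $\tau_0$ above $D_i$.
Insert this segment into $\gamma$, traversed there and back, and cut
$\gamma$ on $D_j$ instead. This does not affect (ii). It does not affect
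(i) either, since we can push a thin finger of an approximating unknot
along the segment. The resulting pieces satisfy (iii).
\end{proof}

\section{The structure theorem}\label{sec:structure}

In this section we show that steady Euler flows on $S^3$ are weakly
stable. An {\em integrable region} is a subset $[a,b]\times T^2$ of
$S^3$, with coordinates $(r,\phi,\theta)$, on which $X$ is tangent to the
tori and $T^2$-invariant.

The following result is an analogue for Euler flows of the structure
theorem of Cieliebak and Volkov~\cite{CV1,CV2}. From their work we also
take the idea of prescribing a new differential and recovering the
$1$-form by Hodge theory. Here the new differential is discontinuous, and
it is close to the old one only in $L^4$.

\begin{theorem}\label{thm:structure}
Let $X$ be a smooth steady Euler flow without zeroes on $S^3$. Then there
exist a (possibly empty) disjoint union $U=U_1\cup\dots\cup U_m$ of
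integrable regions and a continuous $1$-form $\tilde\lambda$ with
$\tilde\lambda(X)>0$ such that:
\begin{itemize}
\item on each $U_j$ the form $\tilde\lambda$ is smooth and
  $T^2$-invariant;
\item $\tilde\lambda$ is smooth and closed on a neighbourhood of $\p U$;
\item on $S^3\setminus U$ we have $d\tilde\lambda=\sigma\om$ for a
  bounded measurable function $\sigma$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\lambda,h$ be as in~\eqref{eq:Euler}, and define the vector field
$Y$ by $i_Y\mu=d\lambda$. Then $dh=-i_Xi_Y\mu$. So $h$ is invariant under
both $X$ and $Y$, and its critical set $Z$ is the set where $Y$ is a
multiple of $X$. Since $L_Xd\lambda=0$ and $L_X\mu=0$, the fields $X$ and
$Y$ commute.

{\bf Step 1. }
Define the bounded measurable function $\sigma$ by $Y=\sigma X$ on $Z$
and $\sigma=0$ outside $Z$. The flow preserves $X$ and $Y$, hence also
$\sigma$. Thus $\int\sigma\,(Xu)\,\mu=0$ for every smooth function $u$,
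which means that $\sigma\om$ is closed in the sense of distributions.

Let $\chi:\R\to[0,1]$ be a smooth function with compact support in the
open set $\R\setminus h(Z)$ of regular values. The form $\chi(h)d\lambda$
is closed because $dh\wedge d\lambda=(Yh)\mu=0$. So
$$
   \eta:=d\lambda-\sigma\om-\chi(h)\,d\lambda
$$
is closed. It vanishes on $Z$ and equals $(1-\chi(h))d\lambda$ outside
$Z$.

By Sard's theorem $h(Z)$ has measure zero. Since $h$ is a submersion
outside $Z$, the set $h^{-1}(h(Z))\setminus Z$ has measure zero too. So
if $\chi$ increases pointwise to $1$ on the regular values, then
$\eta\to0$ in $L^4$ by dominated convergence.

Let $G$ be the Green operator of the Hodge Laplacian and set
$\beta:=d^*G\eta$. Since $H^2(S^3;\R)=0$ we have $d\beta=\eta$. By the
elliptic $L^p$-estimate and the Sobolev embedding $W^{1,4}\subset C^0$,
the form $\beta$ is continuous and
$\|\beta\|_{C^0}\leq c\,\|\eta\|_{L^4}$ for a fixed constant $c$. It is
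smooth outside $Z$ because $\eta$ is. We fix $\chi$ such that
$\lambda_1:=\lambda-\beta$ satisfies $\lambda_1(X)>0$. Then
\begin{equation}\label{eq:lambda1}
   d\lambda_1=\sigma\om+\chi(h)\,d\lambda.
\end{equation}

{\bf Step 2. }
Cover $\supp\chi$ by the interiors of finitely many disjoint compact
intervals of regular values. By Arnold's theorem on commuting vector
fields~\cite[Section~II.1]{AK}, each component of the preimage under $h$
of such an interval $[a,b]$ is of the form $[a,b]\times T^2$, with $r=h$,
and with $X$ and $Y$ tangent to the tori and $T^2$-invariant. The density
of $\mu$ in these coordinates is invariant under $X$ and $Y$, so it
depends only on $r$. Hence $d\lambda=i_Y\mu$ is $T^2$-invariant.
By~\eqref{eq:lambda1}, $d\lambda_1=\chi(r)d\lambda$ is $T^2$-invariant on
this component and vanishes near its boundary.

Let $\bar\lambda$ be the $T^2$-average of $\lambda_1$. Then
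$\bar\lambda(X)>0$, and $\bar\lambda-\lambda_1$ is closed. Its periods on
a boundary torus vanish because $\lambda_1$ is closed there. So
$\bar\lambda-\lambda_1=du$ for a smooth function $u$.

Choose $[a',b']\subset(a,b)$ containing $\supp\chi\cap[a,b]$ in its
interior. Let $\kappa(r)\in[0,1]$ be a cutoff function which is supported
in $(a,b)$ and equals $1$ on $[a',b']$. Set
$\tilde\lambda:=\lambda_1+d(\kappa u)$. Since $X\kappa=0$ we have
$$
   \tilde\lambda(X)=(1-\kappa)\lambda_1(X)+\kappa\bar\lambda(X)>0.
$$
We do this on all components, and let the $U_j$ be the regions
$[a',b']\times T^2$. There $\tilde\lambda=\bar\lambda$, and the remaining
assertions follow from $d\tilde\lambda=d\lambda_1$
and~\eqref{eq:lambda1}.
\end{proof}

It remains to correct the form on the integrable regions.

\begin{corollary}\label{cor:weak}
Every smooth steady Euler flow without zeroes on $S^3$ is weakly stable.
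\end{corollary}

\begin{proof}
Take $U$ and $\tilde\lambda$ from Theorem~\ref{thm:structure}. On $U_j$,
invariance gives
$$
   \tilde\lambda(X)=g(r)>0,\qquad i_Xd\tilde\lambda=-k(r)\,dr
$$
for smooth functions $g,k$, where $k$ vanishes near $\p U_j$. For a
function $\rho(r)$ we have
$$
   i_Xd(\rho\tilde\lambda)=-(\rho'g+\rho k)\,dr.
$$
This vanishes for $\rho_j:=\exp(-\int k/g\,dr)$, which is positive, and
constant near each boundary torus. The region $U_j$ separates $S^3$. So
$\rho_j$ extends to a smooth positive function on $S^3$ which is locally
constant outside $U_j$.

Set $\nu:=\rho_1\cdots\rho_m\,\tilde\lambda$. This form is continuous and
$\nu(X)>0$. On $U$ it is smooth with $i_Xd\nu=0$, so $d\nu$ is a smooth
multiple of $\om$ there. Near $\p U$ it is closed. Outside $U$ we have
$d\nu=\rho_1\cdots\rho_m\,\sigma\om$. Thus $\nu$
satisfies~\eqref{eq:weak}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

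By Corollary~\ref{cor:weak} it suffices to prove
Theorem~\ref{thm:weak}. Let $\nu$ and $\sigma$ satisfy~\eqref{eq:weak}.
We need Stokes' theorem in the following form.

\begin{lemma}\label{lem:Stokes}
Every piecewise smooth singular $2$-chain $D$ satisfies
$$
   \Bigl|\int_{\p D}\nu\Bigr|\leq\|\sigma\|_\infty\int_D|\om|.
$$
\end{lemma}

\begin{proof}
After subdividing, we may assume that $D$ lies in the interior of a flow
box. There $\om=dx\wedge dy$ has constant coefficients. So the
mollifications $\nu_\varepsilon$ of $\nu$ satisfy
$d\nu_\varepsilon=\sigma_\varepsilon\om$ with
$|\sigma_\varepsilon|\leq\|\sigma\|_\infty$. The inequality holds for
$\nu_\varepsilon$ by Stokes' theorem, and $\nu_\varepsilon\to\nu$
uniformly on $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
For small $\delta$, let $\gamma$ be the loop from
Proposition~\ref{prop:almost}, with its pieces $\gamma_1,\dots,\gamma_n$.

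{\bf Bounding the period. }
Let $y_k$ be the initial point of $\gamma_k$, where $y_{n+1}=y_1$, and
let $t_k\in[\tau_0,\tau]$ be the height which $\gamma_k$ gains in its
tube. Let $\gamma_k'$ be the path which follows the orbit of $y_k$ for
the time $t_k$, and then runs horizontally and straight to $y_{k+1}$. The
horizontal part has length at most $2\delta$ in the coordinates of the
flow box. With $m_0:=\min\nu(X)>0$ we get
$$
   \int_{\gamma_k'}\nu\geq m_0\tau_0-O(\delta).
$$
The loop $\gamma_k-\gamma_k'$ projects to a loop of length $O(\delta)$ in
a disc of radius $\delta$. Coning it off in the tube gives a singular
disc of flux $O(\delta^2)$. So by Lemma~\ref{lem:Stokes} we have
$\int_{\gamma_k}\nu\geq m_0\tau_0/2$ for all $k$, once $\delta$ is small.
Applying the lemma again, now to the disc in
Proposition~\ref{prop:almost}(ii), we find
$$
   \frac{n\,m_0\tau_0}{2}\leq\int_\gamma\nu\leq C\,\|\sigma\|_\infty.
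$$
Hence $n$ is bounded independently of $\delta$.

{\bf Passing to the limit. }
Choose a sequence $\delta\to0$ along which $n$ is constant and all $y_k$
and $t_k$ converge. The limits satisfy
$\varphi_{\bar t_k}(\bar y_k)=\bar y_{k+1}$, with
$\bar y_{n+1}=\bar y_1$ and $\bar t_k\geq\tau_0$. So the points
$\bar y_k$ lie on a closed orbit $\Gamma$, and $\sum\bar t_k$ is a
positive multiple $d\geq1$ of its minimal period.

{\bf The knot type. }
Let $V$ be a tubular neighbourhood of $\Gamma$. The tubes containing the
$\gamma_k$ converge to segments of $\Gamma$, so they lie in $\inn V$ for
small $\delta$. Each $\gamma_k$ is homotopic to $\gamma_k'$ within its
tube, and the concatenation of the $\gamma_k'$ converges to the $d$-fold
cover of $\Gamma$. So $\gamma$ represents $d$ times the generator of
$\pi_1(V)\cong\Z$. By Proposition~\ref{prop:almost}(i) there is an unknot
$c\subset\inn V$ in the same class.

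Since $d\neq0$, every meridian disc of $V$ meets $c$, so $\p V$ is
incompressible in $V\setminus c$. If $\Gamma$ were knotted, $\p V$ would
also be incompressible in $S^3\setminus\inn V$. Then
$\pi_1(\p V)\cong\Z^2$ would inject into $\pi_1(S^3\setminus c)\cong\Z$,
which is impossible. Therefore $\Gamma$ is unknotted. This proves
Theorem~\ref{thm:weak}, and with it Theorems~\ref{thm:main}
and~\ref{thm:SHS}.
\end{proof}

\end{document}
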